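\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}

\title{Longest common subsequences of planar random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the length $L_n$ of the longest common subsequence of the first $n$ positions of two independent random walks on $\Z^2$. This is the largest number of meetings that can be arranged by a scheduler who knows both trajectories and may delay either walk. We prove that $L_n$ equals $n^\theta$ up to powers of $\log n$, almost surely and in mean, where $\theta$ is the same for all symmetric irreducible walks of finite range. We also prove that $1/2<\theta<1$. Hence the two classical bounds, which come from the Erd\H{o}s--Szekeres theorem and from counting intersections, are both off by a power of $n$. We deduce that the times at which two independent planar Brownian motions can be matched in increasing order form a set of dimension less than one.
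\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

Let $X$ be a random vector in $\Z^2$. We call its law {\em admissible} if it is symmetric and its support is a finite set that generates $\Z^2$; the simple random walk is the basic example. Let $S$ and $S'$ be independent random walks that start at the origin and have steps distributed as $X$. The length of their {\em longest common subsequence} up to time $n$ is
\begin{equation}
L_n=\max\big\{k:\ S_{i_1}=S'_{j_1},\dots,S_{i_k}=S'_{j_k}\big\},
\end{equation}
where the maximum is over all $0\le i_1<\dots<i_k<n$ and $0\le j_1<\dots<j_k<n$.

Longest common subsequences of random words were first studied by Chv\'atal and Sankoff \cite{CS}, who proved linear growth for independent letters from a fixed alphabet. For a uniform alphabet of large size $k$ the constant is asymptotic to $2/\sqrt k$ \cite{KLM}. In our setting the alphabet is infinite and the letters are strongly dependent, so the usual superadditivity argument says nothing about the order of growth.

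One can also view $L_n$ as the value of a scheduling problem of the kind introduced in \cite{CTW}. At each move a scheduler advances one of the two walks, and tries to make them meet often. Without knowledge of the future steps, the difference of the two positions is again a planar random walk, and the expected number of meetings is $O(\log n)$. A {\em clairvoyant} scheduler, who sees both trajectories in advance, achieves $L_n$ meetings if both walks must move between consecutive ones. The opposite problem, in which a clairvoyant scheduler keeps two walks apart, was solved for large complete graphs in \cite{BSS}.

Classical results give two bounds on $L_n$. The two ranges have about $n/\log^2n$ common points \cite{LG}, and $S$ spends time of order $n/\log n$ on them, so $\E L_n\le Cn/\log n$. In the other direction, there are about $n$ pairs $(i,j)$ with $S_i=S'_j$, and the Erd\H{o}s--Szekeres theorem \cite{ES} together with time reversal leads to $\E L_n\geq n^{1/2-o(1)}$. The exponent $1/2$ would be correct if these pairs were scattered independently. To our knowledge nothing between these bounds was known, nor whether $L_n$ has a growth exponent.

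The closest earlier work concerns increasing subsequences. Angel, Balka and Peres \cite{ABP} showed that the longest increasing subsequence of a one-dimensional walk has length $n^{1/2+o(1)}$, and placed its planar analogue between $n^{1/3}$ and $n^{1/2+o(1)}$. Borga, Da Silva and Gwynne \cite{BDG} obtained power law bounds strictly between $n^{1/2}$ and $n$ for permutations sampled from the Brownian separable permutons. Those permutations are built from a tree, and the proofs use this recursive structure. The intersection times of two planar walks have no exact structure of this kind, since a typical intersection point is revisited at many different scales.

We now state our results.

\begin{theorem}\label{T1}
There is a constant $\theta$ with the following property. For every admissible step law there is $C<\infty$ such that almost surely, for all large $n$,
\begin{equation}\label{E1}
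n^\theta(\log n)^{-C}\le L_n\le n^\theta(\log n)^{C}.
\end{equation}
The same bounds hold for $\E L_n$ when $n$ is large.
\end{theorem}

\begin{theorem}\label{T2}
The exponent satisfies $1/2<\theta<1$.
\end{theorem}

\begin{remark}
We do not identify the value of $\theta$, and the proofs give no useful numerical margin in either inequality.
\end{remark}

For two independent planar Brownian motions $B,B'$ started at the origin, the set of $s\in[0,1]$ with $B_s\in B'[0,1]$ has Hausdorff dimension one; see \cite[Chapter 9]{MP}. Only a smaller set of these times can be matched in order.

\begin{corollary}\label{C1}
Almost surely, the following holds for every $x\in\mathbb R^2$. If $Z\subset[0,1)^2$ is totally ordered in the coordinatewise order and $x+B_s=B'_t$ for all $(s,t)\in Z$, then $Z$ has upper box dimension at most $\theta<1$.
\end{corollary}

In the proofs we translate one walk and consider two quantities, the longest common subsequence for the best translation and its sum over all translations. Section \ref{S2} introduces them and collects the estimates we need. In Section \ref{S3} we use strong approximation to show that, up to logarithms, the first is submultiplicative, the second is supermultiplicative, and the best translation is no better than an average one. Theorem \ref{T1} follows in Section \ref{S4}. The bound $\theta<1$ is proved in Section \ref{S5} by an induction over scales for a weighted second moment, which turns the fact that a Brownian path has zero area into a polynomial saving. The bound $\theta>1/2$ is proved in Section \ref{S6}. There we show that a common subsequence through typical intersections can be rerouted at many scales, and that each rerouting doubles the affected part. Corollary \ref{C1} is proved in Section \ref{S7}.

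\section{General setup}\label{S2}

This section fixes the notation, recalls some facts about random walks, and proves a tail bound for common subsequences.

\subsection{Notation}

We extend $S$ and $S'$ to negative times with independent steps, and put $[n]=\{0,\dots,n-1\}$ and $S[n]=(S_i)_{i\in[n]}$. For finite sequences $u,v$ in $\Z^2$, let $L(u,v)$ be the length of their longest common subsequence and let $L^*(u,v)=\max_{x\in\Z^2}L(x+u,v)$. Define
\[
L_n(x)=L(x+S[n],S'[n]),\qquad L_n^*=\max_{x\in\Z^2}L_n(x),\qquad a(n)=\E L_n^*,\qquad A(n)=\sum_{x\in\Z^2}\E L_n(x).
\]

A {\em meeting} for the {\em shift} $x$ is a pair $(i,j)$ with $x+S_i=S'_j$. A {\em chain} is a set of pairs that can be listed so that both coordinates strictly increase. When the shift is understood, $L(Q)$ is the size of the largest chain of meetings in $Q\subset\Z^2$. The {\em $r$-block} with index $I$ is the time interval $[Ir,(I+1)r)$, and the {\em $r$-cell} $(I,J)$ is the product of the blocks $I$ and $J$. Cells with the same $I$ form a row, and cells with the same $J$ form a column.

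Each pair is a meeting for exactly one shift, so $\sum_xL_n(x)\le n^2$. The functions $a$ and $A$ are nondecreasing and at least $1$. Splitting $[kn]^2$ into $k^2$ cells gives
\begin{equation}\label{E2}
A(kn)\le k^2A(n).
\end{equation}
We will often {\em thin} a finite set of pairs that has at most $D$ elements in each row and column. This means choosing greedily a subset with at most one element in each row and column. The subset keeps at least a fraction $1/(2D)$ of the elements.

The letters $c,C$ denote positive constants that may depend on the step laws and may change between occurrences. We write $U\lesssim V$ for $U\le C(\log n)^CV$, where $n\geq3$. An event holds {\em with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-b})$ for every $b$, uniformly in any auxiliary parameters.

\subsection{Random walk estimates}

Let $q_t(x)=\Pb(S_t=x)$. The local limit theorem \cite[Chapter 2]{LL} gives
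\begin{equation}\label{E3}
\sup_xq_t(x)\le\frac{C}{t+1}\ \text{ for all }t,\qquad q_t(x)+q_{t+1}(x)\ge \frac ct\ \text{ for large $t$ and } |x|\le3\sqrt t.
\end{equation}
Some arguments are needed for one step law only. For these we use the {\em reference walk}, whose steps are uniform on $\{-1,0,1\}^2$. By \cite[Theorem 2.3.11]{LL} it satisfies
\begin{equation}\label{E4}
q_t(x)=\frac{3+o(1)}{4\pi t}\exp\Big(-\frac{3|x|^2}{4t}\Big)\quad\text{as $t\to\infty$, uniformly in }|x|\le t^{3/5}.
\end{equation}

We also use Zaitsev's multidimensional form \cite{Z} of the Koml\'os--Major--Tusn\'ady theorem \cite{KMT}. It implies that for $N\geq2$ an admissible walk can be coupled with a Brownian motion $B$ of the same covariance so that
\begin{equation}\label{E5}
\E\exp\Big(c\max_{0\le k\le N}|S_k-B_k|\Big)\le N^C.
\end{equation}

\begin{lemma}\label{Lcouple}
Let $\tilde S,\tilde S'$ be independent walks with a second admissible step law. Let $\Gamma,\tilde\Gamma$ be the two covariance matrices and $T=\Gamma^{1/2}\tilde\Gamma^{-1/2}$. For every integer $1\le g\le n^2$ one can couple $(S,S')$ with $(\tilde S,\tilde S')$ so that w.o.p.
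\[
|S_{kg}-\sqrt g\,T\tilde S_k|\le\sqrt g\log^2n\quad\text{and}\quad|S'_{kg}-\sqrt g\,T\tilde S'_k|\le\sqrt g\log^2n\qquad\text{for }0\le k\le n.
\]
\end{lemma}

\begin{proof}
Couple $S$ with $B$ by (\ref{E5}) with $N=ng$. The process $g^{-1/2}T^{-1}B_{gt}$ is a Brownian motion of covariance $\tilde\Gamma$, and we couple it with $\tilde S$ by (\ref{E5}) with $N=n$. Glue the two couplings, repeat the construction independently for $S'$, and apply Markov's inequality.
\end{proof}

\begin{lemma}\label{Ltube}
For the reference walk and any $R,\epsilon>0$ there is $c>0$ such that, for all large $r$ and all $z\in\Z^2$ with $|z|\le R\sqrt r$,
\[
\Pb\Big(S_r=z,\ \max_{0\le i\le r}|S_i-iz/r|\le\epsilon\sqrt r\Big)\ge c/r.
\]
\end{lemma}

\begin{proof}
By (\ref{E4}) we have $\Pb(S_r=z)\ge c/r$. Given $S_r=z$, the coordinates of $S$ are independent random walk bridges with steps uniform on $\{-1,0,1\}$. By \cite[Theorem 1.2]{DW}, such a bridge with endpoint $w$ can be coupled with a Brownian bridge of variance $2/3$ per unit time and the same endpoints, so that their uniform distance $\Delta$ satisfies $\E e^{c\Delta}\le Cr^Ce^{w^2/r}$. Hence $\Delta/\sqrt r\to0$ in probability, uniformly in $|w|\le R\sqrt r$. It remains to note that a Brownian bridge on $[0,1]$ stays in any given neighborhood of zero with positive probability.
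\end{proof}

Given $n$ and a shift, we call a cell {\em occupied} if it contains a meeting that lies in $[n]^2$.

\begin{lemma}\label{Lreg}
W.o.p. the following hold for all integers $1\le r\le n$.
\begin{enumerate}
\item[(i)] If $0\le i,i'\le n$ and $|i-i'|\le r$, then $|S_i-S_{i'}|$ and $|S'_i-S'_{i'}|$ are at most $\sqrt r\log n$.
\item[(ii)] For every shift, each row and each column contains at most $\log^5n$ occupied $r$-cells.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Hoeffding's inequality. When (i) holds, an occupied cell $(I,J)$ satisfies
\begin{equation}\label{E6}
|x+S_{Ir}-S'_{Jr}|\le2\sqrt r\log n.
\end{equation}
Fix $y\in\Z^2$ and count the $J\in[n]$ with $|S'_{Jr}-y|\le2\sqrt r\log n$. By (\ref{E3}) this count has mean at most $C\log^3n$ from any starting point. By the Markov property it exceeds $\log^5n$ with probability at most $Ce^{-c\log^2n}$. Only polynomially many $y$ and $r$ are relevant, so a union bound proves (ii) for rows. The same proof applies to columns.
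\end{proof}

Part (i) shows that w.o.p. only shifts with $|x|\le2\sqrt n\log n$ have a meeting in $[n]^2$. Therefore
\begin{equation}\label{E7}
A(n)\lesssim n\,a(n).
\end{equation}

\subsection{Upper tails}

The next lemma applies a standard renewal argument twice, once to each walk. A similar argument is used for increasing subsequences in \cite{ABP}.

\begin{lemma}\label{Ltail}
For all integers $m,k\ge1$ we have $\Pb(L_m^*\ge9k^2a(m))\le2^{1-k}$. Consequently:
\begin{enumerate}
\item[(i)] $\Pb(L_m^*\ge a(m)/2)\ge c$.
\item[(ii)] W.o.p., $L(Q)\le a(r)\log^5n$ for every shift, every $r\le n$ and every $r$-cell $Q$ that intersects $[n]^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a translation invariant function of finite sequences that equals $1$ on single points, does not decrease when a sequence is extended, and is subadditive under concatenation. Put $\mu=\E F(S[m])\ge1$. Cut the sequence $S_0,S_1,\dots$ into consecutive pieces, ending each piece as soon as its $F$-value is at least $2\mu$. Each piece has $F<2\mu+1\le3\mu$. The lengths of the pieces are i.i.d., and by Markov's inequality each is at most $m$ with probability at most $1/2$. If $F(S[m])\ge3k\mu$, then $S[m]$ contains the first $k$ pieces. Hence
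\[
\Pb(F(S[m])\ge3k\mu)\le2^{-k}.
\]
Apply this first, conditionally on $S'$, to $F(u)=L^*(u,S'[m])$, and then to $F(v)=\E L^*(S[m],v)$. This gives the tail bound. It implies $\E(L_m^*)^2\le Ca(m)^2$, so (i) follows from the Paley--Zygmund inequality. For (ii), take $k=\lceil\log^2n\rceil$ and sum over the cells.
\end{proof}

Let $\check L_n^*$ be defined as $L_n^*$, but with $S'[n]$ read backwards. Since the step law is symmetric, $\check L_n^*$ has the same law as $L_n^*$.

\begin{lemma}\label{LES}
W.o.p., for every shift, every set $G\subset[n]^2$ of meetings contains a chain of size at least $|G|/(2a(n)\log^{10}n)$. Moreover, $a(n)\gtrsim\sqrt n$.
\end{lemma}

\begin{proof}
Thin $G$ using Lemma \ref{Lreg}(ii) with $r=1$. By the Erd\H{o}s--Szekeres theorem, the size of the thinned set is at most the product of the lengths of its longest increasing and longest decreasing sequences. The second length is at most $\check L_n^*$, which is at most $a(n)\log^5n$ w.o.p. This proves the first claim. W.o.p. the $n^2$ pairs in $[n]^2$ are shared among $O(n\log^2n)$ shifts, so some shift has $\gtrsim n$ meetings. Thus $L_n^*\gtrsim n/a(n)$ w.o.p., which gives $a(n)^2\gtrsim n$.
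\end{proof}

\section{Coarse graining}\label{S3}

We now compare common subsequences at different scales. The three propositions of this section relate $a$ to itself, $A$ to itself, and $a$ to $A$.

\subsection{The best shift}

\begin{proposition}\label{Psub}
Let $\tilde a$ be the function $a$ for a second admissible step law, possibly equal to the first. W.o.p., for every $r\le n$ and every shift, each chain of meetings in $[n]^2$ visits $\lesssim\tilde a(\lceil n/r\rceil)$ of the $r$-cells. Consequently
\begin{equation}\label{E8}
a(n)\lesssim\tilde a(n),\qquad\text{and}\qquad a(n)\lesssim a(m)\,a(r)\ \text{ if }n=mr.
\end{equation}
\end{proposition}

\begin{proof}
By a union bound we may fix $r$. Put $m=\lceil n/r\rceil$ and use Lemma \ref{Lcouple} with $g=r$. The indices of the cells visited by a chain are weakly increasing in both coordinates. Thinning them by Lemma \ref{Lreg}(ii) gives a chain of indices $(I,J)\in[m]^2$, each of which satisfies (\ref{E6}). By the coupling, the lattice vectors $\tilde S'_J-\tilde S_I$ then lie in one disc of radius $C\log^2n$. A fraction $c\log^{-4}n$ of them are therefore equal, and the corresponding indices form a chain of meetings of $\tilde S$ and $\tilde S'$ for a single shift. So the number of visited cells is at most $C\tilde L_m^*\log^9n$, which is $\lesssim\tilde a(m)$ w.o.p. by Lemma \ref{Ltail}.

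The first part of (\ref{E8}) is the case $r=1$. For the second, multiply the number of visited cells by the bound in Lemma \ref{Ltail}(ii). In both cases the exceptional event is negligible because $L_n^*\le n$.
\end{proof}

\subsection{The sum over shifts}

\begin{proposition}\label{Psuper}
For the reference walk, $A(n^2)\gtrsim A(n)^2$.
\end{proposition}

\begin{proof}
We may assume that $n$ is large. Put $\ell=\log n$, $t=\lceil n\ell^2\rceil$ and $g=\lceil n\ell^6\rceil$. Let $\mathcal G$ be generated by $S_{kg}$ and $S'_{kg}$ for $0\le k\le n$. Let $\mathcal E\in\mathcal G$ be the event that all increments of these two sequences have length at most $\sqrt g\,\ell$; it holds w.o.p. We call a $g$-cell $(I,J)\in[n]^2$ {\em close} for the shift $x$ if $|x+S_{Ig}-S'_{Jg}|\le\sqrt n$, and let $N(x)$ be the size of the largest chain of close cells.

\medskip\noindent{\bf Step 1.} We show that $\sum_x\E[N(x);\mathcal E]\gtrsim nA(n)$. Use Lemma \ref{Lcouple} with $\tilde S,\tilde S'$ also reference walks, and work on the event of that lemma. Fix $y$, and take a chain of $\tilde L_n(y)$ meetings of $y+\tilde S$ and $\tilde S'$. Each of its elements is a close cell for at least $cn$ shifts $x$, and all these shifts lie within $3\sqrt g\,\ell^2$ of $\sqrt g\,y$. The sum of $N(x)$ over that disc is thus at least $cn\tilde L_n(y)$. Each $x$ belongs to $O(\ell^4)$ such discs, so
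\[
\sum_xN(x)\ge cn\ell^{-4}\sum_y\tilde L_n(y).
\]
Taking expectations proves the claim, since $\sum_y\tilde L_n(y)\le n^2$ on the exceptional event.

\medskip\noindent{\bf Step 2.} We show that $\E[L(Q)\mid\mathcal G]\ge cA(n)/t$ on $\mathcal E$, for every shift and every close cell $Q$. Given $\mathcal G$, the two pieces of path that belong to $Q$ are independent bridges. For a bridge with $g$ steps and total displacement $w$, the first $s$ steps have density $q_{g-s}(w-z)/q_g(w)$ relative to the free walk, where $z$ is their sum. If $s\le t+n$, $|w|\le\sqrt g\,\ell$ and $|z|\le4\sqrt n\,\ell$, then (\ref{E4}) shows that the logarithm of this density is
\[
o(1)+O\Big(\frac{s+|z||w|+|z|^2}{g}+\frac{s|w|^2}{g^2}\Big)=o(1).
\]
So the density is at least $1/2$.

We let $S$ take $t$ steps and compare its next $n$ positions with the first $n$ positions of $S'$. Let $y$ be the offset between the starting points of these two segments. For free walks, each value with $|y|\le2\sqrt n\,\ell$ has probability at least $c/t$. Let $\mathcal D$ be the event that two $n$-step walks both have diameter at most $\sqrt n\,\ell$. Restricting to such $y$ and to $\mathcal D$ keeps $z$ in the range above, so
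\[
\E[L(Q)\mid\mathcal G]\ge\frac ct\sum_{|y|\le2\sqrt n\,\ell}\E[L_n(y);\mathcal D]\ge\frac ct\big(A(n)-n^2\,\Pb(\mathcal D^c)\big)\ge\frac{cA(n)}{t}.
\]

\medskip\noindent{\bf Step 3.} For each $x$ choose a largest chain of close cells in a $\mathcal G$-measurable way. Chains of meetings inside these cells can be concatenated. Steps 1 and 2 therefore give $A(ng)\gtrsim A(n)^2$. Finally, $A(ng)\lesssim A(n^2)$ by (\ref{E2}).
\end{proof}

\subsection{Comparison of the two quantities}

\begin{proposition}\label{Pshift}
Suppose that $n$ is large and that $1\le r\le n$ satisfies $a(r)\le a(n)\log^{-12}n$. Then
\[
A(n)\ge c\,(r/n)^5\,\frac{n\,a(n)}{\log n}.
\]
\end{proposition}

\begin{proof}
Put $k=\lceil\log n\rceil$, $h=\lfloor a(n)/(4k)\rfloor$, $\sigma=a(n)\log^{-2}n$ and $m=\lceil n/r\rceil$. Note that $a(n)\ge\log^{12}n$. By Lemmas \ref{Lreg} and \ref{Ltail}, with probability at least $c$ some shift has a chain of at least $a(n)/2$ meetings in $[n]^2$, with at most $\sigma$ of them in any row or column of $r$-cells.

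Go along this chain, alternately keeping $h$ points and skipping $\lceil2\sigma\rceil$ points. The chain is long enough to give $k$ kept groups. Consecutive groups are separated by a full $r$-block in each coordinate, since otherwise two adjacent rows or columns would contain more than $2\sigma$ points. We obtain rectangles $R_1,\dots,R_k$ in increasing position, each a union of $r$-cells intersected with $[n]^2$, which are separated in the same way and satisfy $L(R_s)\ge h$.

There are at most $Cn^2$ choices for the shift and $m^{4k}$ for the rectangles. Fix one choice and $s\geq2$. Condition on all steps of both walks that precede $R_s$, except those of $S$ in the block just before $R_s$. This determines $L(R_1),\dots,L(R_{s-1})$. By (\ref{E3}), the offset between the walks at the first corner of $R_s$ takes each value with probability at most $C/r$, and it is independent of the steps inside $R_s$. The conditional probability that $L(R_s)\ge h$ is therefore at most
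\[
\frac Cr\sum_y\Pb(L_n(y)\ge h)\le\frac{CA(n)}{rh}.
\]
A union bound gives $c\le Cn^2m^{4k}\big(CA(n)/(rh)\big)^{k-1}$. Since $n^{1/(k-1)}$ is bounded, taking the $(k-1)$-st root gives $A(n)\ge crh/m^4$, as claimed.
\end{proof}

\section{Growth exponent}\label{S4}

We first find the growth of $a$ and $A$, and then return to two walks with a common starting point.

\begin{theorem}\label{Tmean}
There is $\theta\in[1/2,1]$ such that for every admissible step law
\[
n^\theta\lesssim a(n)\lesssim n^\theta\qquad\text{and}\qquad n^{1+\theta}\lesssim A(n)\lesssim n^{1+\theta}.
\]
\end{theorem}

\begin{proof}
We begin with the reference walk. By (\ref{E8}), the sequence $f(k)=\log a(2^k)$ satisfies $f(k+l)\le f(k)+f(l)+\varphi(k+l)$ with $\varphi(k)=C\log(k+1)$. Since $\varphi$ is increasing and $\sum_k\varphi(k)/k^2<\infty$, the theorem of de Bruijn and Erd\H{o}s \cite{BE} shows that $f(k)/k$ converges. As $a$ is nondecreasing, $\log a(n)/\log n$ has a limit $\theta$. It lies in $[1/2,1]$ by Lemma \ref{LES} and the bound $a(n)\le n$.

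Iterating $a(n^2)\lesssim a(n)^2$ and $A(n^2)\gtrsim A(n)^2$ gives, uniformly in $k$,
\[
2^{-k}\log a(n^{2^k})\le\log a(n)+C\log\log n,\qquad2^{-k}\log A(n^{2^k})\ge\log A(n)-C\log\log n.
\]
Letting $k\to\infty$ and using (\ref{E7}), we obtain $a(n)\gtrsim n^\theta$ and $A(n)\lesssim n^{1+\theta}$.

Next let $N\le n$ maximize $a(N)/N^\theta$. If $N$ is below a fixed constant, then $a(n)\le Cn^\theta$. Otherwise put $r=\lfloor N\log^{-24}N\rfloor$. Maximality and $\theta\ge1/2$ give $a(r)\le a(N)\log^{-12}N$. Proposition \ref{Pshift} at $N$ then gives $a(N)\lesssim A(N)/N\lesssim N^\theta$. Using maximality again, $a(n)\lesssim n^\theta$.

By the first part of (\ref{E8}), the bounds $n^\theta\lesssim a(n)\lesssim n^\theta$ extend to every admissible law. They show that Proposition \ref{Pshift} applies with $r=\lfloor n\log^{-C}n\rfloor$ for a large $C$, so $A(n)\gtrsim n^{1+\theta}$. The upper bound on $A$ follows from (\ref{E7}).
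\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Since $L_n\le L_n^*$, the upper bounds follow from Theorem \ref{Tmean}, Lemma \ref{Ltail} and the Borel--Cantelli lemma. For the lower bounds it is enough to prove that
\begin{equation}\label{E9}
\Pb\big(L_n<n^\theta\log^{-C}n\big)\le C\log^{-2}n.
\end{equation}
Indeed, the right side is summable along powers of $2$, and $L_n$ is nondecreasing.

Choose an integer $\lambda=\lceil\log^{C_1}n\rceil$, with $C_1\ge3$, such that for all large $n$ and all $r\le n$ we have $A(r)\ge r^{1+\theta}/\lambda$ and w.o.p. $L_r^*\le\lambda r^\theta$. For a constant $b\geq16$ to be fixed later, put
\[
r=\lfloor n\lambda^{-b}\rfloor,\qquad h=r^\theta\lambda^{-3},\qquad\delta=\lambda^3\sqrt r,\qquad t=\lceil\delta^2\rceil,\qquad R=\lambda^{-6}\sqrt n.
\]

\medskip\noindent{\bf Step 1.} We find many blocks of $S'$ that are easy to match. For a sequence $v$ of length $r$ define
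\[
Y(v)=\sum_{|y|\le2\sqrt r\log n}\Pb\big(L(v_0+y+S[r],v)\ge h\big).
\]
The sum has at most $\lambda r$ terms. By Lemma \ref{Lreg}(i) and the choice of $\lambda$,
\[
r^{1+\theta}/\lambda\le A(r)\le\lambda rh+\lambda r^\theta\,\E Y(S'[r])+1.
\]
Hence $\E Y(S'[r])\ge r/(2\lambda^2)$. Call an $r$-block of $S'$ {\em rich} if its value of $Y$ is at least $r/(4\lambda^2)$. The blocks are rich independently, each with probability at least $1/(4\lambda^3)$. So w.o.p. any $\lambda^4$ consecutive blocks in $[n]$ include a rich one. By Lemma \ref{Lreg}(i), every point of $S'[n]$ then lies within $\delta$ of the starting point of a rich block contained in $[n]$. By (\ref{E3}), $S'[n]$ has diameter at least $4R$ except with probability $C\lambda^{-12}$. From now on we fix a path $S'$ with these two properties.

\medskip\noindent{\bf Step 2.} We let $S$ make repeated trials. A trial lasts $3t$ steps. The first one starts at time $0$, and each later one starts at the first time after the previous trial at which $S$ is within $\delta$ of $S'[n]$. At the start of a trial there is a rich block beginning within $2\delta$ of $S$. The trial succeeds if the $r$ positions of $S$ starting $t$ or $t+1$ steps later have a common subsequence of length at least $h$ with that block. By (\ref{E3}), the conditional probability of success is at least
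\[
\frac ct\cdot\frac{r}{4\lambda^2}\ge c\lambda^{-8}.
\]
Thus w.o.p. one of the first $\lambda^9$ trials succeeds.

\medskip\noindent{\bf Step 3.} We check that these trials end before time $n$. W.o.p. each of them ends at a point $z$ within $d=3\delta\log n$ of $S'[n]$. The polygonal curve through $S'[n]$ crosses every annulus around $z$ with radii between $d$ and $R$. By the invariance principle, in each dyadic annulus the polygonal curve of $S$ has conditional probability at least $c$ of making a loop around $z$ before it reaches the outer circle. Such a loop brings $S$ within $\delta$ of $S'[n]$. So the next trial starts before $S$ has moved a distance $R$ from $z$, except with probability
\[
C(d/R)^c\le C\lambda^{c(10-b/2)}.
\]
We fix $b$ so large that this is at most $C\lambda^{-10}$. W.o.p. moving a distance $R$ takes at most $R^2\log^2n$ steps, and $\lambda^9(3t+R^2\log^2n)<n$. Hence $L_n\ge h$ except with probability $C/\lambda$. Since $h\gtrsim n^\theta$, this proves (\ref{E9}).
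\end{proof}

\section{Strict inequalities: Upper bound}\label{S5}

In this section we prove that $\theta<1$. The bound $\E L_n\le Cn/\log n$ cannot be fed into (\ref{E8}), because that inequality loses several logarithms. We use instead a recursion that loses only constants. It carries a weight that pays for blocks with unusually large displacement, a device also found in the dyadic inductions of \cite{LF,DW}.

Let $D_n$ and $D'_n$ be the diameters of $\{S_0,\dots,S_n\}$ and $\{S'_0,\dots,S'_n\}$, and define
\[
W_n=1+\frac{D_n+D'_n}{\sqrt n},\qquad V(n)=\sum_x\E\big[L_n(x)^2\,W_n\big].
\]

\begin{proposition}\label{Pupper}
There is an integer $m\ge2$ such that $V(mr)\le\frac12m^3V(r)$ for all $r\ge1$.
\end{proposition}

\begin{proof}
We will choose a large $K$ and then $m\ge K^2$. The constants $C$ in this proof do not depend on $K$, $m$ or $r$. Put $n=mr$.

For a shift $x$, let $N(x)$ be the number of rows plus the number of columns that contain an occupied $r$-cell. Each time a chain enters a new cell it enters a new row or a new column, so it visits at most $N(x)$ cells. By the Cauchy--Schwarz inequality,
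\begin{equation}\label{E10}
V(n)\le\sum_{Q}\sum_x\E\big[L(Q)^2\,N(x)\,W_n\big],
\end{equation}
where $Q$ runs over the $m^2$ cells in $[n]^2$.

Fix $Q=(I,J)$. Inside the expectation, replace the summation variable $x$ by $y=x+S_{Ir}-S'_{Jr}$, and then fix $y$. Let $\mathcal F$ be generated by the $r$ steps of $S$ in block $I$ and the $r$ steps of $S'$ in block $J$. Let $w$ be the weight $W_r$ computed from these steps. Then $L(Q)$ and $w$ are $\mathcal F$-measurable, and $\sum_y\E[L(Q)^2w]=V(r)$. By (\ref{E10}) it suffices to show that
\begin{equation}\label{E11}
\E[NW_n\mid\mathcal F]\le Cmw/K,
\end{equation}
and to take $K\ge2C$.

Given $\mathcal F$, the rest of the two paths consists of four independent walks, which run forwards and backwards from the ends of the two blocks. Each has diameter $O(\sqrt n)$ in $L^2$, so
\begin{equation}\label{E12}
\E[W_n^2\mid\mathcal F]^{1/2}\le C(1+w/\sqrt m)\le C(1+w/K).
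\end{equation}

\medskip\noindent{\bf Case 1.} Suppose that $w>K$. Then (\ref{E11}) follows from (\ref{E12}) and $N\le2m$.

\medskip\noindent{\bf Case 2.} Suppose that $w\le K$. Let $U$ be the set of lattice points within $K\sqrt r$ of $S'[n]$. Block $J$ contributes at most $CK^2r$ points to $U$. The other points lie within $(K/\sqrt m)\sqrt n$ of two walks with at most $n$ steps each. A planar Brownian path has zero area, and the rescaled squared diameters of these walks are uniformly integrable. So Donsker's theorem shows that
\[
\E[\,|U|\mid\mathcal F\,]\le K^{-4}n
\]
for all $r\geq1$, once $m$ is large enough in terms of $K$.

Consider a block of $S$ that is separated from block $I$ by at least $n/K^2$ steps. Its diameter exceeds $K\sqrt r$ with probability at most $CK^{-2}$. If it does not, then its row can be occupied only if its endpoint nearer to block $I$, after the shift, lies in $U$. By (\ref{E3}) this has probability at most $CK^2n^{-1}\cdot K^{-4}n=CK^{-2}$. There are at most $Cm/K^2$ other blocks, and the same reasoning applies to columns. Hence $\E[N\mid\mathcal F]\le Cm/K^2$, and so $\E[N^2\mid\mathcal F]\le Cm^2/K^2$. Together with (\ref{E12}) and $w\ge1$, this gives (\ref{E11}).
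\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{T2}]
For $n=m^k$, Proposition \ref{Pupper} gives $V(n)\le Cn^{3-\eta}$, where $\eta=\log2/\log m>0$. By Lemma \ref{Lreg}(i) and the Cauchy--Schwarz inequality, $A(n)^2\lesssim nV(n)$. Theorem \ref{Tmean} now gives $2+2\theta\le4-\eta$, so $\theta\le1-\eta/2$.
\end{proof}

\section{Strict inequalities: Lower bound}\label{S6}

In this section we prove that $\theta>1/2$, working with the reference walk. Because Theorem \ref{Tmean} is accurate up to powers of $\log n$, it suffices to improve Lemma \ref{LES} by a factor that grows faster than every such power.

\subsection{Rerouting a chain}

Fix $K\ge2$ and a shift. For an $r$-cell $Q=(I,J)$ we write $Q+(s,t)$ for the cell $(I+s,J+t)$.

\begin{definition}\label{Dred}
A cell $Q$ is {\em redundant} if the following hold.
\begin{enumerate}
\item[(a)] Both $L(Q+(3,-5))$ and $L(Q+(5,-3))$ are at least $L(Q)$.
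\item[(b)] If $Q+(s,t)$ contains a meeting, $\min(|s|,|t|)\le11$ and $\max(|s|,|t|)\le20K$, then either $s=t=0$, or $s\ge2$ and $t\le-2$.
\end{enumerate}
A chain is {\em balanced} if any two of its points $(i,j)\neq(i',j')$ satisfy $K^{-1}\le|j-j'|/|i-i'|\le K$.
\end{definition}

For a pair $z$, let $h_k(z)$ be the number of $r\in\{10,10^2,\dots,10^k\}$ for which the $r$-cell containing $z$ is redundant.

\begin{lemma}\label{Lroute}
Let $\mathcal C$ be a finite balanced chain of meetings and let $k\ge0$. There is a chain of at least $\sum_{z\in\mathcal C}2^{h_k(z)}$ meetings, all within $\ell^\infty$-distance $6\cdot10^k$ of $\mathcal C$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ take $\mathcal C$ itself. For $k\ge1$ put $r=10^k$. Let $Q_1,\dots,Q_p$ be the redundant $r$-cells visited by $\mathcal C$, let $\mathcal C_l=\mathcal C\cap Q_l$, and let $\mathcal C_0$ be the rest of $\mathcal C$.

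Suppose that $\mathcal C$ visits $Q_l+(s,t)$ with $(s,t)\ne(0,0)$. Then $st\ge0$, because $\mathcal C$ is a chain. If $\min(|s|,|t|)\le11$, then balance gives $\max(|s|,|t|)\le12K+1$, which contradicts (b). Hence
\begin{equation}\label{E13}
s,t\ge12\qquad\text{or}\qquad s,t\le-12.
\end{equation}

Apply the induction hypothesis to $\mathcal C_l$ for $l\geq1$. It gives a chain within distance $6r/10$ of $Q_l$. By (b) the eight cells around $Q_l$ contain no meetings, so this chain lies in $Q_l$. Thus $L(Q_l)\ge\sum_{z\in\mathcal C_l}2^{h_{k-1}(z)}$. The two cells in (a) are in increasing position, so their union contains a chain $\Gamma_l$ of size at least
\[
2L(Q_l)\ge\sum_{z\in\mathcal C_l}2^{h_k(z)}.
\]
Let $\Gamma_0$ be the chain given by the induction hypothesis for $\mathcal C_0$, on which $h_k=h_{k-1}$.

For each $0\le l\le p$, the cell of any point of $\Gamma_l$ differs by at most $5$ in each index from the cell of some point of $\mathcal C_l$. By (\ref{E13}), points from different $\Gamma_l$ are therefore strictly ordered in both coordinates. The union of $\Gamma_0,\dots,\Gamma_p$ is the required chain.
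\end{proof}

\subsection{Frequency of redundant cells}

\begin{lemma}\label{Lfreq}
There are absolute constants $c,r_0>0$ such that for every $K\geq2$, every $r\ge r_0$ and every $r$-cell $Q$,
\[
\sum_{(i,j)\in Q}\Pb\big(Q\text{ is redundant for the shift }S'_j-S_i\big)\ge\frac{c\,r^2}{\log^4K}.
\]
\end{lemma}

\begin{proof}
We may assume that $Q=(0,0)$. All positions and distances in the plane are measured in units of $\sqrt r$ in this proof.

\medskip\noindent{\bf Step 1.} Let $\nu$ give mass $r^{-2}9^{-2r}$ to each pair $(u,v)$ of $r$-step paths of the reference walk, with arbitrary starting points. Call $(u,v)$ a {\em cross} if
\[
|u_i-(2i/r-1,0)|\le\tfrac14\quad\text{and}\quad|v_i-(0,2i/r-1)|\le\tfrac14\qquad\text{for }0\le i\le r.
\]
Let $\mathcal X$ be the set of crosses. Let $M$ be the number of $(i,j)\in[r]^2$ with $u_i=v_j$, and let $L$ be the size of the largest chain of such pairs. We claim that
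\begin{equation}\label{E14}
\int_{\mathcal X}M\,d\nu\ge cr,\qquad\int_{\mathcal X}M^2\,d\nu\le Cr^2.
\end{equation}

The first integral is $r^{-2}$ times the sum, over $i$, $j$ and lattice sites $z$, of the probability that two walks pinned at $u_i=v_j=z$ form a cross. Take $i,j$ within $r/100$ of $r/2$ and $|z|\le1/100$, which gives at least $cr^3$ terms. For these it is enough that $u_k-u_0$ and $v_k-v_0$ stay within $1/20$ of $(2k/r,0)$ and $(0,2k/r)$. This has probability at least $c$ by Lemma \ref{Ltube}. For the second integral, note that a cross has meetings only at $O(r)$ possible sites $z$. By (\ref{E3}), given $u_i=v_j=z$ the mean of $M$ is at most
\[
\sum_{i',j'\in[r]}\frac{C}{1+|i-i'|+|j-j'|}\le Cr.
\]
This proves (\ref{E14}).

Let $\mu$ be a median of $L$ under the measure $M\,d\nu$ on $\mathcal X$. Put $\mathcal X_-=\mathcal X\cap\{L\le\mu\}$ and $\mathcal X_+=\mathcal X\cap\{L\ge\mu\}$. By (\ref{E14}) and the Cauchy--Schwarz inequality,
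\begin{equation}\label{E15}
\int_{\mathcal X_-}M\,d\nu\ge cr,\qquad\nu(\mathcal X_+)\ge c.
\end{equation}

\medskip\noindent{\bf Step 2.} Fix $(u,v)\in\mathcal X_-$. Use $u$ and $v$ as block $0$ of a first and a second path, and extend both in the two time directions by independent walks. We describe an event on which $Q$ is redundant for these paths. Define points $P_{-12},\dots,P_{13}$ by
\begin{gather*}
P_{-12}=(-20,0),\qquad P_{-11}=\dots=P_0=(-1,0),\qquad P_1=(1,0),\qquad P_2=(2,0),\\
P_3=P_5=(2,-3),\qquad P_4=P_6=P_7=\dots=P_{12}=(4,-3),\qquad P_{13}=(20,-3),
\end{gather*}
and let $\rho(x_1,x_2)=(-x_2,-x_1)$. We require the following.
\begin{enumerate}
\item For $|s|\le12$, block $s$ of the first path stays within $1/3$ of the linear motion from $P_s$ to $P_{s+1}$, and block $-s$ of the second path stays within $1/3$ of the linear motion from $\rho P_{s+1}$ to $\rho P_s$.
\item The pairs of blocks $(3,-5)$ and $(5,-3)$ are elements of $\mathcal X_+$, translated by a fixed lattice point nearest to $(3,-3)$.
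\item The four walks that continue outwards from the blocks $\pm12$ avoid the disc of radius $10$ about the origin for $20Kr$ steps.
\end{enumerate}
Condition (2) gives part (a) of Definition \ref{Dred}. For part (b), consider first $|s|,|t|\le12$. By (1), the first path has $|x_1|>1/2$ in the blocks $s\neq0$, and the second has $|x_1|<1/2$ in the blocks $t\ge-1$. Likewise the second path has $|x_2|>1/2$ in the blocks $t\neq0$, and the first has $|x_2|<1/2$ in the blocks $s\le1$. So a meeting in the cell $(s,t)$ forces $s=t=0$, or $s\ge2$ and $t\le-2$. All blocks with index between $-11$ and $11$ lie in the disc of radius $10$, so (3) rules out the remaining cells in (b).

\medskip\noindent{\bf Step 3.} We show that (1)--(3) have probability at least $c\log^{-4}K$. Prescribe the two crosses in (2), and reveal the blocks outwards from block $0$. Each of the four prescribed blocks has probability $9^{-r}$. The blocks $2$ and $4$ of the first path and $-2$ and $-4$ of the second must arrive at prescribed sites. By Lemma \ref{Ltube}, each does so while staying within $1/20$ of a linear motion with probability at least $c/r$. For every other block we allow any arrival site within $1/4$ of its target point, and the same lemma gives probability at least $c$. Summing over the two crosses, (1) and (2) hold with probability at least $c\,\nu(\mathcal X_+)^2\ge c$.

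Each walk in (3) starts at distance at least $19$ from the origin. By the planar gambler's ruin estimate \cite[Section 6.4]{LL}, it reaches distance $100K$ before entering the disc of radius $10$ with probability at least $c/\log K$. By the maximal inequality it then avoids that disc for $20Kr$ further steps with probability at least $1/2$. The four walks are independent, which proves the claim.

\medskip\noindent{\bf Step 4.} The sum in the lemma equals $\sum_x\E[M;\,Q\text{ is redundant for the shift }x]$, where $M$ counts the meetings in $Q$. It does not change if both paths are translated so that the second starts at a given site $v_0$, and summing over $x$ is then summing over $u_0$. Crosses have at most $Cr$ possible values of $v_0$. Averaging over these values and using Step 3 and (\ref{E15}), we find that the sum is at least
\[
\frac{r^2}{Cr}\cdot\frac{c}{\log^4K}\int_{\mathcal X_-}M\,d\nu\ge\frac{c\,r^2}{\log^4K}.\qedhere
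\]
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of the lower bound in Theorem \ref{T2}]
Suppose that $\theta=1/2$, and let $n$ be a large power of $10$. By Theorem \ref{Tmean}, Proposition \ref{Psub} and Lemmas \ref{Lreg}--\ref{LES}, there is $\lambda=\log^{C_2}n$, with $C_2\geq1$, such that the following statements hold w.o.p. for all shifts and all $r\le n$.
\begin{enumerate}
\item[(A)] At most $\lambda n$ shifts have a meeting in $[n]^2$, and $L_n^*\le\lambda\sqrt n$.
\item[(B)] A chain of meetings in $[n]^2$ has at most $\lambda\sqrt r$ points in any row or column of $r$-cells, and visits at most $\lambda\sqrt{n/r}$ of the $r$-cells.
\item[(C)] Every set $G\subset[n]^2$ of meetings contains a chain of size at least $|G|/(\lambda\sqrt n)$.
\end{enumerate}
Put $K=2\lceil\lambda^{12}\rceil$, and let $k$ be the largest integer with $10^k\le\sqrt n$.

\medskip\noindent{\bf Step 1.} We find a long chain that lies in many redundant cells. For $z=(i,j)\in[n/10,9n/10)^2$, compute $h_k(z)$ with the shift $S'_j-S_i$. This square is a union of $r$-cells for each $r\in\{10,\dots,10^k\}$. So Lemma \ref{Lfreq} gives
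\[
\E\sum_zh_k(z)\ge2Hn^2,\qquad\text{where }H=\frac{c\log n}{(\log\log n)^4}.
\]
Since $h_k\le\log n$, the expected number of $z$ with $h_k(z)\ge H$ is at least $Hn^2/\log n$. Hence there is a realization of the walks that satisfies (A)--(C) and has at least $n^2/\lambda$ such pairs. We fix it. By (A), at least $n/\lambda^2$ of these pairs are meetings for one shift. By (C) they contain a chain $\mathcal C$ with $|\mathcal C|\ge\sqrt n/\lambda^3$.

\medskip\noindent{\bf Step 2.} We pass to a balanced subchain. Suppose that $(i,j),(i',j')\in\mathcal C$ and $|j-j'|>K|i-i'|$. Let $r$ be the power of $2$ with $r/2<|i-i'|\le r$, and put $R=Kr/2$. Then $R<|j-j'|<n$, so the two points lie in different $R$-cells. Moving along $\mathcal C$ from $(i,j)$ towards $(i',j')$, we reach the first or the last point of $\mathcal C$ in the $R$-cell of $(i,j)$. Its first coordinate is within $r$ of $i$.

By (B), at most $2\lambda\sqrt{n/R}$ points of $\mathcal C$ are first or last in their $R$-cell. For each of them, at most $3\lambda\sqrt r$ points of $\mathcal C$ have a first coordinate within $r$ of its own. We sum over $r$ and repeat the argument with the coordinates exchanged. The number of points of $\mathcal C$ that belong to a pair violating balance is then at most
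\[
C\lambda^2\sqrt{n/K}\,\log n\le C\lambda^{-4}\sqrt n\,\log n.
\]
We may take $C_2\ge2$, since (A)--(C) only weaken as $\lambda$ grows. The last bound is then less than $|\mathcal C|/2$. Deleting these points leaves a balanced chain of size at least $\sqrt n/(2\lambda^3)$.

\medskip\noindent{\bf Step 3.} Apply Lemma \ref{Lroute} to this balanced chain. The new chain lies within $6\sqrt n$ of $[n/10,9n/10)^2$, and hence in $[n]^2$. By (A),
\[
\frac{2^H\sqrt n}{2\lambda^3}\le L_n^*\le\lambda\sqrt n.
\]
This gives $H=O(\log\log n)$, which is false for large $n$. Hence $\theta\neq1/2$, and Theorem \ref{Tmean} shows that $\theta>1/2$.
\end{proof}

\section{Example: Brownian motion}\label{S7}

We finish by transferring the upper bound to the continuum.

\begin{proof}[Proof of Corollary \ref{C1}]
Let $N_n$ be the largest size of a weakly increasing family of distinct pairs $(I,J)\in[n]^2$ for which the vectors $B'_{J/n}-B_{I/n}$ lie within $4n^{-1/2}\log n$ of each other. W.o.p. both Brownian motions oscillate by at most $n^{-1/2}\log n$ on every interval $[I/n,(I+1)/n]\subset[0,1]$. On this event, for any $x$ and $Z$ as in the statement, the pairs $(\lfloor ns\rfloor,\lfloor nt\rfloor)$ with $(s,t)\in Z$ form such a family. So $Z$ is covered by $N_n$ squares of side $1/n$.

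By (\ref{E5}) we can couple the sequences $\sqrt{2n/3}\,B_{k/n}$ and $\sqrt{2n/3}\,B'_{k/n}$ with independent reference walks $S$ and $S'$, with error at most $\log^2n$ w.o.p. Along any family as above, $S'_J-S_I$ then takes $O(\log^4n)$ values. Keep the most frequent value and thin by Lemma \ref{Lreg}(ii). This gives a chain of meetings for one shift, so $N_n\lesssim L_n^*\lesssim n^\theta$ w.o.p. The Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABP} O.~Angel, R.~Balka and Y.~Peres, \emph{Increasing subsequences of random walks}, Math. Proc. Cambridge Philos. Soc. \textbf{163} (2017), 173--185.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Scheduling of non-colliding random walks}, in Sojourns in Probability Theory and Statistical Physics III, Springer, 2019.

\bibitem{BDG} J.~Borga, W.~Da Silva and E.~Gwynne, \emph{Power-law bounds for increasing subsequences in Brownian separable permutons and homogeneous sets in Brownian cographons}, Adv. Math. \textbf{439} (2024).

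\bibitem{BE} N.~G. de Bruijn and P.~Erd\H{o}s, \emph{Some linear and some quadratic recursion formulas. II}, Indag. Math. \textbf{14} (1952), 152--163.

\bibitem{CS} V.~Chv\'atal and D.~Sankoff, \emph{Longest common subsequences of two random sequences}, J. Appl. Probab. \textbf{12} (1975), 306--315.

\bibitem{CTW} D.~Coppersmith, P.~Tetali and P.~Winkler, \emph{Collisions among random walks on a graph}, SIAM J. Discrete Math. \textbf{6} (1993), 363--374.

\bibitem{DW} E.~Dimitrov and X.~Wu, \emph{KMT coupling for random walk bridges}, Probab. Theory Related Fields \textbf{179} (2021), 649--732.

\bibitem{ES} P.~Erd\H{o}s and G.~Szekeres, \emph{A combinatorial problem in geometry}, Compositio Math. \textbf{2} (1935), 463--470.

\bibitem{KLM} M.~Kiwi, M.~Loebl and J.~Matou\v{s}ek, \emph{Expected length of the longest common subsequence for large alphabets}, Adv. Math. \textbf{197} (2005), 480--498.

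\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady, \emph{An approximation of partial sums of independent RV's, and the sample DF. I, II}, Z. Wahrsch. Verw. Gebiete \textbf{32} (1975), 111--131, and \textbf{34} (1976), 33--58.

\bibitem{LL} G.~F. Lawler and V.~Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{LF} G.~F. Lawler and J.~A. Trujillo Ferreras, \emph{Random walk loop soup}, Trans. Amer. Math. Soc. \textbf{359} (2007), 767--787.

\bibitem{LG} J.-F. Le Gall, \emph{Propri\'et\'es d'intersection des marches al\'eatoires. I}, Comm. Math. Phys. \textbf{104} (1986), 471--507.

\bibitem{MP} P.~M\"orters and Y.~Peres, \emph{Brownian Motion}, Cambridge University Press, 2010.

\bibitem{Z} A.~Yu. Zaitsev, \emph{Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments}, ESAIM Probab. Statist. \textbf{2} (1998), 41--108.

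\end{thebibliography}

\end{document}
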